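# Hénon maps with infinitely many strange attractors

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every $b\in(-1,1)$ there are values of $a$ for which the Hénon map $f_{a,b}(x,y)=(1-ax^2+y,\,bx)$ has infinitely many strange attractors, each supporting an SRB measure. For every $k$, the parameters $(a,b)$ with at least $k$ strange attractors form a set of positive area. The case $k=2$, with $b>0$ small, is due to Benedicks and Palmisano.

## 1. Introduction

A compact set $\Lambda$ is a **strange attractor** of a surface diffeomorphism $f$ if:

- **(S1)** $\Lambda=\bigcap_{n\ge0}f^n(U)$ for a relatively compact open set $U$ with $f(\overline U)\subset U$;
- **(S2)** $\Lambda$ is the closure of the unstable manifold of a saddle periodic orbit;
- **(S3)** $\Lambda$ is the support of an ergodic SRB measure with one positive and one negative Lyapunov exponent;
- **(S4)** some $z\in\Lambda$ with dense forward orbit satisfies $\|Df^n(z)v\|\ge e^{\kappa n}$ for all $n\ge 0$, for some unit vector $v$ and some $\kappa>0$.

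Condition (S4) follows from (S3). Take a typical point, a vector $v$ with exponent greater than $\kappa>0$, and pass to their images at a time minimizing $\log\|Df^nv\|-\kappa n$. Distinct strange attractors are disjoint: if two meet, a typical orbit of each enters the trapping region of the other.

### Previous results

Benedicks and Carleson [BC] found a strange attractor for a positive measure set of Hénon maps, and Benedicks and Young [BY] constructed its SRB measure. Mora and Viana [MV] and Berger [B1] treated general perturbations of the quadratic family.

The best coexistence result for strange attractors in the Hénon family that I know of is that of Benedicks and Palmisano [BP]: **two** coexist on a set of positive area, with $b>0$ small. Berger [B2] constructed Hénon maps with two renormalization domains. In families with at least three parameters, one strange attractor can coexist with infinitely many sinks [BMP], or with two period-doubling Cantor attractors [P].

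Infinitely many strange attractors were obtained by Colli [C] on surfaces, by Leal [L] in higher dimension, and by Barrientos and Rojas [BR] for locally generic families in dimension at least three. These constructions perturb in an infinite-dimensional space of maps or families, so they do not apply to a prescribed family such as Hénon's.

### New results

Let $f_p$, $p=(a,t)$, be a $C^\infty$ family of surface diffeomorphisms. In the Hénon family, $t=b$. A saddle $P$ has multipliers $0<|\lambda|<1<|\mu|$ with respect to a chosen period. It is *dissipative* if $|\lambda\mu|<1$. We write $W^s(P)$ and $W^u(P)$ for the invariant manifolds of its orbit.

Suppose an unstable arc and a stable arc have a quadratic tangency at $p_0$. Parametrize the first by $\omega_p$, and write the second as a regular zero set $\{\varphi_p=0\}$. The critical value $\Delta(p)$ of $\varphi_p\circ\omega_p$ is a *splitting function*. The tangency is *nondegenerate* if $\partial_a\Delta(p_0)\neq0$. It then persists along a smooth graph $a=g(t)$, called a *tangency arc*.

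For fixed $b$, a *Newhouse interval* is an open interval of values of $a$ on which some saddle of $f_{a,b}$ persists and has a nondegenerate homoclinic tangency for a dense set of $a$. Let $\mathcal N_b$ be the union of these intervals.

**Theorem A.** *The set $\mathcal N_b$ is nonempty for $0<|b|<1$, and it meets $(1,2)$ when $|b|$ is small. For Lebesgue almost every $b\in(-1,1)$ and every nonempty open interval $W\subset\mathcal N_b$:*

1. *there is $a\in W$ such that $f_{a,b}$ has infinitely many strange attractors;*
2. *for every $k$, the set of $a\in W$ such that $f_{a,b}$ has at least $k$ strange attractors has positive Lebesgue measure.*

*In particular, for every $k$, the parameters in $(0,2)\times(0,1)$ with at least $k$ strange attractors form a set of positive area. Those with infinitely many form a set of Hausdorff dimension at least $1$.*

Theorem A comes from a result about general unfoldings. Fix an integer $r\ge2$. Sternberg's theorem with parameters [IY] gives $M=M(r)\ge2$ with the following property. If $|\lambda|^i|\mu|^j\ne1$ for $1\le i,j\le M$ at $p_0$, then for $p$ near $p_0$ the saddle has linearizing coordinates that are $C^{r+10}$ jointly in the point and the parameter. We call such a saddle *nonresonant*.

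**Theorem B.** *Let $a=g(t)$ be a homoclinic tangency arc in a $C^\infty$ two-parameter family of surface diffeomorphisms. Assume that at $t=t_0$ the saddle is dissipative and nonresonant, and that $\frac{d}{dt}|\lambda\mu|(g(t),t)\neq0$. Then there is a compact interval $J$ around $t_0$ such that, for every $\varepsilon>0$, some $g_\infty\in C^r(J)$ with $\|g_\infty-g\|_{C^r}<\varepsilon$ has the following properties.*

1. *For all $t\in J$ outside a set of measure $\varepsilon$, the map $f_{g_\infty(t),t}$ has infinitely many strange attractors.*
2. *For every $k$ there is a $C^r$ neighbourhood of $g_\infty$ such that, for each $h$ in it, $f_{h(t),t}$ has at least $k$ strange attractors for all $t\in J$ outside a set of measure $\varepsilon$.*

Thus some $C^r$ curves of Hénon maps have infinitely many strange attractors on a set of positive length. These curves are special, so this does not contradict Palis's conjecture on finiteness of attractors.

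### Method

The known parameter sets with a strange attractor are nowhere dense, so one cannot add attractors by nesting open sets of parameters. However, the *measure estimate* for these sets holds on an open set of one-parameter families. We therefore nest open sets of **curves** in the parameter plane.

Near a tangency arc we find new tangency arcs, of length about $1/n$, that cross the $n$th renormalization strip. They are exponentially close to the old arc, so many of them can be spliced into it by a $C^r$-small change. We repeat this, and select parameters only on the limit curve.

Secondary tangency curves that cross renormalization strips appear in [BMP], building on [BP]. Measure estimates that are uniform over nearby families are used in [C].

## 2. Attractors near the quadratic family

Let $q=q_A$ be the map $X\mapsto X^2+A$, with $A\in(-2,-1.8]$. Its fixed points are $\alpha<0<\beta$, and its core is $\mathcal C=[A,q(A)]$. Put
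$$F_A(X,Y)=(X^2+A+Y,\,0),\qquad D=[-4,4]\times[-1,1].$$
The saddles $(\alpha,0)$ and $(\beta,0)$ of $F_A$ have horizontal local unstable manifolds. Their local stable manifolds are given by $X^2+A+Y=\alpha$ and $X^2+A+Y=\beta$. For $F$ near $F_A$, let $\alpha_F$ be the continuation of $(\alpha,0)$.

Local invariant manifolds depend smoothly on parameters and continuously on the family, also for noninvertible maps. In particular, $C^{r+3}$ convergence of families gives $C^r$ convergence of the splitting functions used below.

The inverse branch $X\mapsto-\sqrt{X-A}$ is decreasing and maps $\operatorname{int}\mathcal C$ smoothly into itself. It has no 2-cycle, because the points of the 2-cycle of $q$ have product $A+1<0$. Its iterates therefore converge to $\alpha$. Iterating a piece of the local unstable manifold gives:

**(G)** *For each compact interval $\mathcal C'\subset\operatorname{int}\mathcal C$ and each $F$ close to $F_A$, the manifold $W^u(\alpha_F)$ contains a graph $\Gamma$ over $\mathcal C'$. It converges, with derivatives, to $\mathcal C'\times\{0\}$ as $F\to F_A$.*

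The only parameter exclusion result we need is the following.

**Berger's theorem** [B1]. *For every $\eta>0$ there are $\ell,\delta>0$ with the following property. If $B\in C^2(\mathbb R^3,\mathbb R^2)$ and $\|B\|_{C^2}<\delta$, then for all $A\in[-2,-2+\ell]$ outside a set of measure $\eta\ell$, the map $(X^2+A,0)+B(X,Y,A)$ has an ergodic hyperbolic SRB measure. The unstable manifolds of a positive measure set of points cross the stable manifold of the fixed point near $(\alpha,0)$ transversally.*

The measure estimate is the Main Theorem of [B1]. The last sentence is part of the construction there: the measure is obtained by inducing on nearly horizontal unstable curves, which nearly vertical arcs of that stable manifold cut into puzzle pieces (see also [BYo]). We use it only to identify the support of the measure. Taking $B=0$ shows that $\ell\to0$ as $\eta\to0$, since periodic windows accumulate at $-2$.

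We need (S1) and (S2) for both signs of the Jacobian. Related statements appear in [BC, BV, K], and the area argument below comes from [BC].

For $A$ near $-2$, the set $q^{-2}[\alpha,-\alpha]$ consists of four disjoint intervals in $\operatorname{int}\mathcal C$, each mapped diffeomorphically onto $[\alpha,-\alpha]$ by $q^2$. Choose three of them, $Z_1,Z_2,Z_3$, continuously in $A$. Let $\mathcal A$ be the open set of $A>-2$ near $-2$ for which the orbit of $0$ meets the interior of each $Z_i$.

**Lemma 1.** *The set $\mathcal A$ has one-sided Lebesgue density $1$ at $-2$.*

*Proof.* Let $\Phi_A$ be the entire linearizing map with $\Phi_A(0)=\beta$, $\Phi_A'(0)=-1$ and $q(\Phi_A(w))=\Phi_A(2\beta w)$. It depends continuously on $A$, and $\Phi_{-2}(w)=2\cos\sqrt w$. We have $\beta-q^2(0)=(\frac83+o(1))(A+2)$. Hence, for $A=-2+4^{-j}s$,
$$q_A^{j+2}(0)\longrightarrow 2\cos\sqrt{8s/3}\qquad(j\to\infty).$$
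For almost every $s>0$ the limit has a dense orbit under $q_{-2}$. For such $s$, continuity gives $-2+4^{-j}s\in\mathcal A$ for all large $j$. Dominated convergence on $0<s\le4$ proves the lemma. ∎

**Lemma 2.** *Let $A\in\mathcal A$. There is a rectangle $V\subset\operatorname{int}D$ such that every embedding $F$ of $D$ sufficiently $C^2$-close to $F_A$ satisfies*
$$F(V)\subset\operatorname{int}V,\qquad K:=\bigcap_{j\ge0}F^j(V)=\overline{W^u(\alpha_F)}.$$

*Proof.* Take $V=[A-\epsilon_1,q(A)+\epsilon_2]\times[-\epsilon_0,\epsilon_0]$ with $\epsilon_0\ll\epsilon_1\ll\epsilon_2\ll1$. Since $0<q(A)<|A|$, we have $F_A(V)\subset\operatorname{int}V$ and $F_A^3(V)\subset\mathcal C\times\{0\}$. So for $F$ close to $F_A$, the rectangle is trapping, $|\det DF|\le\frac12$, and $K$ lies as close to $\mathcal C\times\{0\}$ as we wish. Clearly $\overline{W^u(\alpha_F)}\subset K$. We prove the reverse inclusion.

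*One-dimensional preparation.* By Singer's theorem [MS], $q$ has at most one nonrepelling cycle, and the immediate basin of that cycle contains $0$. This basin contains no endpoint of $Z_i$, since these are preimages of $\alpha$. As the orbit of $0$ meets $\operatorname{int}Z_i$, so does the cycle.

Choose an open interval $Z_i'\Subset\operatorname{int}Z_i$ meeting the orbit of $0$ and the nonrepelling cycle, if there is one. Set
$$H_i=q^2\big(\{X\in\mathcal C:\ q^j(X)\notin Z_i'\text{ for all }j\ge0\}\big).$$
The set in braces is compact and forward invariant, and contains neither $0$ nor a nonrepelling cycle. By Mañé's theorem [MS], $H_i$ is uniformly expanding. Also $H_i\subset\operatorname{int}\mathcal C$, because a point of $\mathcal C$ reaches $\partial\mathcal C$ in two steps only through $0$. Take $\Gamma$ as in (G), with all $Z_i$ and $H_i$ in the interior of $\mathcal C'$.

*A disc bounded by invariant manifolds.* Two arcs of $W^s(\alpha_F)$ cross $V$ from bottom to top near $X=\pm\alpha$ and bound a box $S$. For each $i$, a subarc of $\Gamma$ near $Z_i$ is mapped by $F^2$ onto a graph $\gamma_i$ joining these two arcs. The $\gamma_i$ are disjoint because $F$ is injective. Relabel so that $\gamma_2$ lies between the other two. Let $\mathcal R\subset S$ be the closed disc between $\gamma_1$ and $\gamma_3$.

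Suppose $z\in K$ has first coordinate in $Z_2'$. The $F^2$-image of the short vertical segment from $z$ to $\Gamma$ lies in $S$, meets $\gamma_2$, and avoids $\gamma_1\cup\gamma_3$ by injectivity. Hence $F^2(z)\in\mathcal R$.

Now take any $z\in K$, with backward orbit $z_j=F^{-j}(z)=(X_j,Y_j)\in K$.

*Case 1: $X_j\in Z_2'$ infinitely often.* Then $z\in F^j(\mathcal R)$ for infinitely many $j$. The areas of these discs tend to zero, so the distance from $z$ to their boundaries tends to zero. Each boundary consists of arcs of $W^u(\alpha_F)$ and of stable arcs that converge to $\alpha_F$. Thus $z\in\overline{W^u(\alpha_F)}$.

*Case 2: $X_j\in Z_2'$ finitely often.* Choose $k$ and $\epsilon$, independent of $F$, such that the $2\epsilon$-neighbourhood of $H_2$ lies in $\mathcal C'$ and $|(q^k)'|\ge8$ there. By compactness, the middle term of a sufficiently long and fine pseudo-orbit near $\mathcal C$ that avoids $Z_2'$ is $\epsilon$-close to $H_2$. After replacing $z$ by a backward iterate, we may therefore assume that every $X_j$ is $\epsilon$-close to $H_2$.

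Fix $\epsilon'\ll\epsilon$. Call $Y=w(X)$, $|X-X_j|\le\epsilon$, a *$j$-graph* if $|w|,|w'|\le\epsilon'$. The map $F^k$ is $C^1$-close to $(q^{k-1}(q(X)+Y),0)$, so the image of a $j$-graph contains a $(j-k)$-graph. A vertical segment of length $l$ is mapped to a curve of width $O(l)$ and height $o(1)\,l$, where $o(1)\to0$ as $F\to F_A$. So the vertical distance from the orbit to the graph is multiplied by at most $O(\epsilon')+o(1)\le\frac12$.

Starting from a piece of $\Gamma$ at $j=ik$ gives $\operatorname{dist}(z,W^u(\alpha_F))\le2^{-i}$ for every $i$. ∎

**Proposition 3.** *For every $\eta>0$ there are $\ell\in(0,\frac1{100})$ and $\delta>0$ with the following property. Put $I=[-2+\ell/2,-2+\ell]$. If $(G_A)_{A\in I}$ is a family of embeddings of $D$ that is $\delta$-close to $(F_A)$ in $C^2(I\times D)$, then $G_A$ has a strange attractor in $\operatorname{int}D$ for all $A\in I$ outside a set of measure $\eta|I|$.*

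*Proof.* Apply Berger's theorem with a constant at most $\eta/4$. By Lemma 1, we can take it so small that $\ell<\frac1{100}$ and some compact set $\mathcal A_0\subset\mathcal A\cap I$ satisfies $|I\setminus\mathcal A_0|<\eta\ell/4$. By compactness, for small $\delta$ Lemma 2 applies to $G_A$ for all $A\in\mathcal A_0$.

Substitute $Y=\epsilon\widetilde Y$, taking first $\epsilon$ and then $\delta$ small. On $I\times[-4,4]^2$ the family becomes a $C^2$-small perturbation of $(X^2+A,0)$. Extend the perturbation to a $C^2$-small function on $\mathbb R^3$. Every invariant probability measure of the extended map is supported in $[-3,3]^2$, where nothing has changed.

Thus, outside a subset of $I$ of measure $\eta\ell/2=\eta|I|$, both Lemma 2 and Berger's theorem apply. Let $\mathfrak m$ be the SRB measure. Its support contains the unstable manifold of almost every point, since the conditional densities are positive [LY]. By the inclination lemma, the support contains $\overline{W^u(\alpha_{G_A})}=K$. Hence $\mathfrak m(V)>0$. Ergodicity gives $\mathfrak m(V)=1$, so $\operatorname{supp}\mathfrak m=K$. This proves (S1)–(S3). ∎

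## 3. Renormalization

We use the classical rescaling of [PT], keeping track of both parameters. Suppose a dissipative nonresonant saddle $P$ has a quadratic homoclinic tangency at $p_0=(a_0,t_0)$. In a linearizing rectangle, the period map is
$$L(x,y)=(\lambda x,\mu y).$$
An iterate $T=(T_1,T_2)$ of $f_p$ follows the tangency orbit from the $y$-axis to the $x$-axis. Rescale $y$ so that the critical point of $T_2(0,\cdot)$ is at $y=1$. Taylor's formula gives
$$
\begin{aligned}
T_1(x,1+s)&=x_*+xh_4+sh_5,\\
T_2(x,1+s)&=\nu+cx+ds^2+x^2h_1+xsh_2+s^3h_3 .
\end{aligned}
$$
Here $\lambda,\mu,x_*,\nu,c,d$ are functions of $p$, the $h_i$ are functions of $(p,x,s)$, and all are at least $C^{r+3}$. The function $\nu$ is a splitting function. We have $d\ne0$ because the tangency is quadratic, and $c\ne0$ because $T$ is a diffeomorphism. Define
$$\Psi_{n,p}(X,Y)=\Big(\lambda^nx_*+\frac{Y}{cd\mu^{2n}},\ 1+\frac X{d\mu^n}\Big),\qquad F_{n,p}=\Psi_{n,p}^{-1}L^nT\,\Psi_{n,p},$$
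$$A_n(p)=d\mu^{2n}\big(\nu+cx_*\lambda^n-\mu^{-n}\big).$$

**Lemma 4.** *There is $\rho<1$ such that, for $p$ in a fixed neighbourhood of $p_0$ and $(X,Y)$ in any fixed compact set,*
$$F_{n,p}=F_{A_n(p)}+R_n(p,\cdot),\qquad \|R_n\|_{C^{r+3}}=O(\rho^n).\tag{1}$$
*The norm is taken in all the variables $(p,X,Y)$.*

*If the tangency is nondegenerate, with arc $a=g(t)$, then for $t$ near $t_0$ and bounded $A$ the equation $A_n(a,t)=A$ has a solution $a=a_n(A,t)$ with*
$$\|a_n(A,t)-g(t)\|_{C^{r+3}}=O(\rho^n).\tag{2}$$

*Proof.* Write $(x,1+s)=\Psi_{n,p}(X,Y)$. Substitution shows that the two components of $R_n$ are
$$d\big[(\mu^nx)^2h_1+(\mu^nx)(\mu^ns)h_2+s(\mu^ns)^2h_3\big],\qquad cd(\lambda\mu)^n\big[(\mu^nx)h_4+(\mu^ns)h_5\big].$$
The function $\mu^ns=X/d$ is bounded in $C^{r+3}$. The functions $x$, $s$, $(\lambda\mu)^n$ and $\mu^nx=(\lambda\mu)^nx_*+Y/(cd\mu^n)$ are exponentially small in $C^{r+3}$, since each parameter derivative costs a factor $O(n)$. This proves (1).

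In the nondegenerate case, $(\nu,t)$ are local coordinates in parameter space. The equation reads $\nu=\mu^{-n}-cx_*\lambda^n+A\mu^{-2n}/d$. Its right side is exponentially small in $C^{r+3}$, so the implicit function theorem gives (2). ∎

When $A_n(p)$ is bounded and $n$ is large, the relevant orbits of $L$ stay in the linearizing rectangle. Then $F_{n,p}=\Psi_{n,p}^{-1}f_p^N\Psi_{n,p}$ for some $N=N(n)$. A strange attractor $K\subset\operatorname{int}D$ of $F_{n,p}$ gives the strange attractor
$$\Lambda=\bigcup_{0\le i<N}f_p^i(\Psi_{n,p}K)\tag{3}$$
of $f_p$. Its SRB measure is the average of the $N$ images of the measure on $K$.

**Lemma 5.** *There is $A_0\in(-2,-1.85)$ with the following property. Let families of embeddings $G^{(n)}_{A,t}$ of $D$ converge in $C^{r+3}$ to $F_A$, for $A$ near $A_0$ and $t$ in a compact interval. For large $n$, the saddle near $(\alpha,0)$ has a transverse homoclinic point. It also has a quadratic homoclinic tangency whose splitting function converges in $C^r$ to a function $\Delta^0(A)$ with a simple zero at $A_0$.*

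*Proof.* Put $u=-\alpha$ and $v=-A=u+u^2$. Then
$$q^3(0)+\alpha=(v^2-v)^2-v-u.$$
This is negative at $u=0.95$, positive at $u=1$, and has positive $u$-derivative in between. Let $A_0$ correspond to its zero.

The stable manifold contains an arc near $(-\alpha,0)$ with a defining function converging to $X^2+A+Y-\alpha$. The graph $\Gamma$ of (G) crosses this arc transversally. Along the third image of $\Gamma$ near $X=0$, the defining function converges to $q^4(X)-\alpha$. This has a nondegenerate critical point at $0$, with critical value
$$\Delta^0(A)=(q^3(0)+\alpha)(q^3(0)-\alpha).$$
The second factor does not vanish at $A_0$. ∎

For a saddle, put $\theta=-\log|\lambda|/\log|\mu|$. Call a homoclinic tangency arc **strong** if, at each of its points:

- $\mu<0$ and $\theta>M$;
- the saddle has a transverse homoclinic point;
- the derivative of $\theta$ along the arc is nonzero.

The inequality $\theta>M$ implies nonresonance and $|\lambda|\mu^2<1$. A tangency arc of the same saddle that is $C^1$-close to a strong arc is strong.

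**Proposition 6.** *Under the hypotheses of Theorem B, there is a compact interval $J$ around $t_0$ on which $g$ is a $C^r$ limit of strong arcs.*

*Proof.* Take $J$ so small that Lemma 4 applies and the derivative of $|\lambda\mu|$ along the arc does not vanish. Apply Lemma 5 to $F_{n,(a_n(A,t),t)}$. We obtain a new saddle with a transverse homoclinic point, and with a nondegenerate tangency along $A=A_n^*(t)$, where $A^*_n\to A_0$ in $C^r(J)$. By (2), the arcs $a=a_n(A_n^*(t),t)$ converge to $g$ in $C^r$.

Let $\lambda_n,\mu_n,\theta_n$ refer to the new saddle along its arc. Then $\mu_n\to2\alpha(A_0)<-1$ in $C^1$, and $\lambda_n\mu_n=(\lambda\mu)^n\det DT$. Therefore
$$\frac{\theta_n(t)}n\longrightarrow-\frac{\log|\lambda\mu|(g(t),t)}{\log|2\alpha(A_0)|}\qquad\text{in }C^1(J).$$
The limit is positive and has nonzero derivative. So the new arcs are strong for large $n$. ∎

## 4. Adding an attractor while keeping a tangency

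This is the main step.

**Proposition 7.** *Let $g\in C^r(J)$, and suppose that near $t_0\in\operatorname{int}J$ its graph is a strong arc for a saddle $P$. Let $\eta\in(0,1)$ and $\varrho>0$. There is $C>0$ such that, for infinitely many $n$, there are $g_n\in C^r(J)$ and closed intervals*
$$J_n'\subset J_n\subset[t_0-C/n,\,t_0+C/n],\qquad |J_n|\ge\frac1{Cn},\qquad|J_n'|\ge(1-\eta)|J_n|,$$
*with the following properties.*

1. *The function $g_n-g$ is supported in $J_n$ and tends to $0$ in $C^r$.*
2. *Over $J_n'$, the graph of $g_n$ is a strong arc for $P$.*
3. *There is $\varrho_n>0$ such that, for every $h$ sufficiently close to $g_n$ in $C^r(J_n)$ and all $t\in J_n$ outside a set of measure $\eta|J_n|$, the map $f_{h(t),t}$ has a strange attractor $\Lambda$ with $\varrho_n<\operatorname{dist}(\Lambda,P)<\varrho$.*

*Proof.* Use the coordinates of Section 3 at $p_0=(g(t_0),t_0)$. Take $I$ and $\delta$ from Proposition 3 with $\eta/10$ in place of $\eta$. Choose concentric compact intervals $I\subsetneq I'\subsetneq I''$ with $|I''|\le(1+\eta/10)|I|$. Introduce rescaled parameters $(A,\tau)$ by
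$$p_n(A,\tau)=\big(a_n(A,t_0+\tau/n),\ t_0+\tau/n\big).$$

The transverse homoclinic orbit provides an arc $x=\xi(p,y)$ of $W^u(P)$ and an arc $y=\zeta(p,x)$ of $W^s(P)$, with $\xi(p_0,0)\neq0$ and $\zeta(p_0,0)\ne0$. So for large $m$ and $j$, the graphs
$$x=\lambda^m\xi(p,\mu^{-m}y),\qquad y=\mu^{-j}\zeta(p,\lambda^jx)\tag{4}$$
cross the linearizing rectangle and lie in $W^u(P)$ and $W^s(P)$ respectively.

**Step 1: an unstable leaf that moves across the rescaled picture.** Choose an even integer $m=m(n)$ with $\lambda^2<\lambda^m\mu^{2n}\le1$ at $p_0$. Then $m/n\to2/\theta_0$, where $\theta_0=\theta(p_0)$. Hence, as smooth functions of $p$,
$$\frac1n\log(\lambda^m\mu^{2n})\longrightarrow2\Big(1-\frac{\theta}{\theta_0}\Big)\log|\mu|.$$
Let $\kappa$ be the derivative of the limit along the arc at $t_0$. It is nonzero because the arc is strong. By (2) and Taylor's formula,
$$\log(\lambda^m\mu^{2n})(p_n(A,\tau))-\log(\lambda^m\mu^{2n})(p_0)\longrightarrow\kappa\tau$$
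in $C^{r+3}$ on compact sets.

In the chart $\Psi_{n,p}$, with $p=p_n(A,\tau)$, the first graph in (4) is
$$Y=cd\,\lambda^m\mu^{2n}\,\xi\Big(p,\mu^{-m}\big(1+\tfrac{X}{d\mu^n}\big)\Big)-cdx_*(\lambda\mu^2)^n.$$
The last term is exponentially small. Along a subsequence of $n$, these graphs therefore converge to
$$Y=Y_0e^{\kappa\tau},\qquad Y_0\ne0,\tag{5}$$
in $C^{r+3}$ on compact sets of $(A,\tau,X)$.

**Step 2: a heteroclinic tangency arc.** Let $Q$ be the saddle of $F_{n,p}$ near $(\beta,0)$. Evaluate a defining function of its local stable manifold along the second image of the leaf from Step 1. The limit is
$$X\longmapsto q_A^2\big(X^2+A+Y_0e^{\kappa\tau}\big)-\beta.\tag{6}$$

Let $\sigma$ be the sign of $Y_0$, and put $\psi(A)=\sigma\beta-A$. Since $A=\beta-\beta^2$,
$$\psi=\beta^2\quad(\sigma=+1),\qquad \psi=-\frac{(A+2)\beta}{1+\beta}\quad(\sigma=-1).$$
In both cases $\psi$ has the sign of $Y_0$, so we can define
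$$\tau_*(A)=\kappa^{-1}\log\big(\psi(A)/Y_0\big).$$
On $I''$ we have $\beta\approx2$ and $\beta'\approx-\frac13$, while $A+2<0.011$ varies by a factor less than $2.2$. The formulas for $\psi$ show that $\tau_*'\neq0$ and $\max|\tau_*'|\le3\min|\tau_*'|$ on $I''$.

The map $q^2$ is a local diffeomorphism at $\sigma\beta$ and sends it to $\beta$. So near the curve $\tau=\tau_*(A)$, the function (6) has a nondegenerate critical point at $X=0$. Its critical value is a nonvanishing multiple of $Y_0e^{\kappa\tau}-\psi(A)$. Both partial derivatives of this critical value are nonzero on the curve.

For large $n$, it follows that $W^u(P)$ and $W^s(Q)$ have a nondegenerate tangency along a curve $\tau=\tau_n(A)$, with $\tau_n\to\tau_*$ in $C^r(I'')$. Put
$$t_n(A)=t_0+\tau_n(A)/n,\qquad J_n=t_n(I''),\qquad J_n'=t_n(I').$$
For large $n$ we have $\max|t_n'|\le4\min|t_n'|$, and these intervals have the required positions and lengths. In the original parameters, the tangency arc is the graph of $\hat g_n(t)=a_n(t_n^{-1}(t),t)$. The $i$th derivative of $t_n^{-1}$ is $O(n^i)$, so (2) gives
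$$\|\hat g_n-g\|_{C^r(J_n)}=O(n^r\rho^n).\tag{7}$$

**Step 3: $W^u(Q)$ crosses $W^s(P)$.** Fix a small $\epsilon>0$, and consider the long strip
$$S_n=\{3/2\le X\le\epsilon|d\mu^n|,\ |Y|\le1\}.$$
On its image under $\Psi_{n,p}$ we have $x=O(\mu^{-2n})$ and $|s|\le\epsilon$. Write $F_{n,p}=(F_1,F_2)$. On $S_n$,
$$\partial_XF_1=\mu^n\partial_yT_2=2X(1+O(\epsilon))+o(1),\qquad \partial_YF_1=\frac{\partial_xT_2}{c}=1+O(\epsilon)+o(1).$$
Moreover $F_2=cd(\lambda\mu^2)^n(T_1-x_*)$ tends to zero with its first derivatives in $(X,Y)$.

Consider a graph $Y=w(X)$ in $S_n$ that starts at $Q$, extends to the right, and satisfies $|w|,|w'|\le\frac1{10}$. By these estimates, its image is a graph with the same bounds over an interval at least twice as long. The part of the image lying in $S_n$ is a true image under $f_p^N$, since the corresponding orbits of $L$ stay in the linearizing rectangle.

Starting with the local unstable manifold, we conclude that $W^u(Q)$ contains such a graph reaching the right end of $S_n$. In the coordinates $(x,y)$ it has $x=O(\mu^{-2n})$ and $dx/dy=O(|\mu|^{-n})$. It is therefore $C^1$-close to one of the segments
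$$\{0\}\times[1-\epsilon,1],\qquad \{0\}\times[1,1+\epsilon].$$

At $p_0$, each of these segments crosses $W^s(P)$ transversally at an interior point. To see this, use $\mu<0$ to fix a large $j$ for which $\mu^{-j}\zeta(p_0,0)$ has the sign of $d$. The function
$$s\longmapsto d^{-1}\Big[T_2(0,1+s)-\mu^{-j}\zeta\big(p_0,\lambda^jT_1(0,1+s)\big)\Big]$$
is strictly convex on $[-\epsilon,\epsilon]$, negative at $0$, and positive at $\pm\epsilon$. So it has a simple zero on each side of $0$. By (4), these zeros are the required intersections.

Since $p_n(A,\tau)\to p_0$ uniformly, for large $n$ the manifold $W^u(Q)$ crosses $W^s(P)$ transversally. The intersection point depends smoothly on the parameter in a neighbourhood of the whole arc $\hat g_n$.

**Step 4: homoclinic tangency arcs.** Fix a large $n$. The preimages under $f_p^N$ of the stable arc found in Step 3 contain arcs converging to $W^s_{\rm loc}(Q)$. The convergence is in $C^{r+3}$, jointly with the parameter. Indeed, $Q$ is nonresonant for large $n$, because its stable multiplier tends to $0$ while its unstable multiplier stays near $4$. In linearizing coordinates at $Q$, these arcs have the form of the second graph in (4).

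Replace $W^s_{\rm loc}(Q)$ by these arcs in Step 2. The splitting functions converge in $C^r$. Hence $\hat g_n$ is a $C^r(J_n)$ limit of homoclinic tangency arcs of $P$. By (7), those close enough to $\hat g_n$ are strong.

**Step 5: attractors along all nearby curves.** By construction, $A_n(\hat g_n(t),t)=t_n^{-1}(t)$. Let $h$ lie in a sufficiently small open neighbourhood $\mathcal U_n$ of $\hat g_n$ in $C^r(J_n')$. Then $t\mapsto A_n(h(t),t)$ has an inverse $\tilde t$ on $I$ that is $C^r$-close to $t_n$.

The curve $p(A)=(h(\tilde t(A)),\tilde t(A))$ is $C^r$-close to $p_n(A,\tau_n(A))$, whose first two derivatives are $O(1/n)$. By (1), for large $n$ the family
$$F_{n,p(A)}=F_A+R_n(p(A),\cdot)$$
is $\delta$-close to $(F_A)$ in $C^2(I\times D)$. Proposition 3 gives a strange attractor (3) for all $A\in I$ outside a set of measure $\eta|I|/10$.

By the distortion bound on $t_n$, if $\mathcal U_n$ is small, the image of this exceptional set under $\tilde t$ has measure at most $\eta|J_n|/2$. The same bound holds for $J_n\setminus\tilde t(I)$.

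For $z\in\Psi_{n,p}(K)$, the point $L^{\lfloor n/2\rfloor}T(z)\in\Lambda$ is exponentially close to $P$. So $\operatorname{dist}(\Lambda,P)<\varrho$ for large $n$. On the other hand, $\Psi_{n,p}(D)$ is close to $(0,1)$ and avoids the orbit of $P$. Thus $\bigcup_{i<N}f_p^i\Psi_{n,p}(D)$ avoids $P$. Compactness gives a lower bound $\varrho_n>0$ for the distance, uniform in $h\in\mathcal U_n$ and in $t$.

**Step 6: splicing.** By Step 4, choose a strong arc $\tilde g_n$ over $J_n$ that lies within $\rho^n$ of $\hat g_n$ in $C^r$ and whose restriction to $J_n'$ belongs to $\mathcal U_n$. Both components of $J_n\setminus J_n'$ have length comparable to $1/n$. So there is a cutoff $\chi_n$, supported in $J_n$ and equal to $1$ near $J_n'$, with $\|\chi_n\|_{C^r}=O(n^r)$. Set
$$g_n=g+\chi_n(\tilde g_n-g).$$
By (7), $\|g_n-g\|_{C^r}=O(n^{2r}\rho^n)\to0$. This proves property 1. Property 2 holds by construction, and property 3 follows from Step 5. ∎

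## 5. Proof of Theorem B

Take $J$ from Proposition 6, and assume $\varepsilon<|J|$. Choose a strong arc $g^0$ over $J$ with $\|g^0-g\|_{C^r}<\varepsilon/2$, and let $P$ be its saddle. Let $B_0\subset C^r(J)$ be a closed ball around $g^0$ of radius less than $\varepsilon/2$, so small that $P$ persists along every curve in it. Put $U_0=J$, $d_0=1$ and $\varepsilon_k=2^{-k-1}\varepsilon$.

For $k\ge1$ we construct closed balls $B_k\subset\operatorname{int}B_{k-1}$ with centres $g^k$ and radii tending to $0$, finite unions of closed intervals $U_k\subset U_{k-1}$, and numbers $0<d_k<d_{k-1}$, such that:

- **(a)** $g^k$ is a strong arc for $P$ over each component of $U_k$, and $|U_{k-1}\setminus U_k|\le\varepsilon_k$;
- **(b)** for every $h\in B_k$ and all $t\in U_{k-1}$ outside a set of measure $\varepsilon_k$, the map $f_{h(t),t}$ has a strange attractor $\Lambda$ with $d_k<\operatorname{dist}(\Lambda,P)<d_{k-1}$.

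Suppose step $k-1$ is complete. Apply Proposition 7 to $g^{k-1}$ at every point of $\operatorname{int}U_{k-1}$, with $\eta=\varepsilon_k/(2|J|)$ and $\varrho=d_{k-1}$. Let $\mathcal V$ be the family of all resulting intervals $J_n\subset U_{k-1}$ whose associated perturbation is smaller than half the radius of $B_{k-1}$.

For each $l>0$, the union of the interiors of the members of $\mathcal V$ shorter than $l$ has positive upper density at every point of $\operatorname{int}U_{k-1}$. By the Lebesgue density theorem, its complement in $U_{k-1}$ is null. So almost every point of $U_{k-1}$ lies in arbitrarily short members of $\mathcal V$. By Vitali's covering theorem, finitely many disjoint members cover $U_{k-1}$ up to measure $\varepsilon_k/2$.

Add the corresponding perturbations to $g^{k-1}$, and call the result $g^k$. Their supports are disjoint, so $g^k\in\operatorname{int}B_{k-1}$. Let $U_k$ be the union of the corresponding intervals $J_n'$, and let $d_k$ be the least of the corresponding numbers $\varrho_n$. Then (a) holds, and (b) holds on every sufficiently small ball $B_k$ around $g^k$. This completes the induction.

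Let $g_\infty$ be the common point of the balls. It lies in the interior of each of them. For $h\in B_k$, discard $J\setminus U_k$ and the first $k$ exceptional sets in (b). The discarded measure is at most $2\sum_{j\ge1}\varepsilon_j=\varepsilon$. Every remaining parameter has $k$ strange attractors, which are distinct because their distances to $P$ differ. This proves assertion 2.

For $h=g_\infty$, the same estimate applies to all $k$ at once. This proves assertion 1. ∎

## 6. Proof of Theorem A

Take $r=2$. For $a\ne0$, the map $f_{a,b}$ is linearly conjugate to each of
$$(X,Y)\mapsto(X^2-a+Y,\ bX),\qquad (u,v)\mapsto(u^2-a+bv,\ u).\tag{8}$$
Let $\mathcal E_k$ be the set of $(a,b)$, $0<|b|<1$, with at least $k$ strange attractors. Let $\mathcal T_b$ be the set of $a$ for which a nonresonant saddle of $f_{a,b}$ has a nondegenerate homoclinic tangency.

**Lemma 8.** *The set $\mathcal E_k$ is Lebesgue measurable.*

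*Proof.* In (S1) we may take $U$ to be a finite union of rational discs. Fix such a $U$. Consider triples $(p,\mathfrak m,z)$, where $f_p(\overline U)\subset U$, $\mathfrak m$ is a probability measure on $\overline U$, and $z\in U$ is a saddle of a given period. The compact sets
$$\bigcap_n f_p^n(\overline U),\qquad \operatorname{supp}\mathfrak m,\qquad \overline{W^u(z)}$$
depend semicontinuously on the triple, so their equality is a Borel condition.

Invariance and ergodicity are also Borel conditions. For an ergodic measure, the SRB property in (S3) says that the entropy is positive and equals the top Lyapunov exponent [LY]. Both quantities are iterated countable limits of Borel functions of $(p,\mathfrak m)$.

Imposing these conditions for $k$ distinct attractors exhibits $\mathcal E_k$ as a countable union of projections of Borel sets. It is therefore analytic, and hence measurable. ∎

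**Lemma 9.** *Fix $0<|b|<1$. Along the continuation in $a$ of any saddle, the resonant parameters are isolated. In particular, $\mathcal T_b$ is dense in $\mathcal N_b$.*

*Proof.* Let $N$ be the period. The product $\lambda\mu=(-b)^N$ is constant, so resonance restricts the trace $\lambda+\mu$ to a finite set. The trace is analytic in $a$, so it suffices to show that it is not constant.

The equations $u_{i+1}=u_i^2-a+bu_{i-1}$, $i\in\mathbb Z/N$, define a complex algebraic curve. On the irreducible component containing our saddle, $a$ is nonconstant and hence unbounded. As $|a|\to\infty$, the equations give first $\max|u_i|=O(|a|^{1/2})$ and then $|u_i|\sim|a|^{1/2}$ for every $i$. The trace is therefore asymptotic to $\prod_i2u_i$, which is unbounded. ∎

**Lemma 10.** *For $0<|b|<1$, the sets $\mathcal T_b$ and $\mathcal N_b$ are nonempty. For small $|b|$, both meet $(1,2)$.*

*Proof.* By Newhouse's theorem for one-parameter families [N, R, PT], every nondegenerate homoclinic tangency of a dissipative saddle is a limit of Newhouse intervals. So it suffices to treat $\mathcal T_b$.

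For small $|b|$, apply Lemma 5 to the first family in (8). It gives a nondegenerate tangency near $a=-A_0\in(1.85,2)$. The saddle is nonresonant because $\theta\to\infty$ as $b\to0$.

For general $b$ we use the following results. The first is computer-assisted, and none is needed for small $|b|$.

- There is $a_*$ such that the second map in (8) is a hyperbolic horseshoe exactly for $a>a_*$, and has entropy $\log2$ exactly for $a\ge a_*$. An unstable arc of a fixed point $P$ and a stable arc of a fixed point $Q$, possibly equal to $P$, are tangent at $a_*$. For $a$ near $a_*$, these arcs meet exactly when the entropy is $\log 2$ [AI, Main Theorem and Section 5].
- When the entropy is $\log2$, tangencies are quadratic [BS].
- When the entropy is $\log 2$, all bounded complex orbits are real, and any two saddles, equal or not, are joined by a transverse connecting orbit [BLS].

In particular $a_*>0$, since a real 2-cycle requires $4a\ge3(1-b)^2$. Near the tangency, the two arcs are disjoint for $a<a_*$ and have two real transverse intersections for $a>a_*$. So their splitting function changes sign at $a_*$.

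By the inclination lemma, arcs of $W^s(P)$ disjoint from the given arc of $W^s(Q)$ converge to it in $C^2$, uniformly for $a$ near $a_*$. Their splitting functions are analytic, are nonzero at $a_*$, and change sign at parameters tending to $a_*$. By Lemma 9, we obtain a parameter $a_0$ at which $P$ is nonresonant and has a quadratic homoclinic tangency. Its analytic splitting function $\Delta$ has a zero of some odd order $k$.

Apply Section 3 at $a_0$, with $b$ fixed. In an analytic Morse coordinate $s$ on the unstable arc, and with a suitable sign of $\Delta$, the function $\nu(a)$ is the critical value of $e(s,a)(\Delta(a)+s^2)$. Here $e$ is a nonvanishing $C^2$ function, the quotient of two defining functions of the stable arc. The critical point is $O(\Delta)$, so
$$\nu=e\Delta+O(\Delta^2),\qquad \nu'=e\Delta'+O(\Delta).$$
Thus $\nu$ changes sign at $a_0$, and $|\nu'|\ge c_0|\nu|^{1-1/k}$ nearby for some $c_0>0$.

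At the ends of a small fixed interval around $a_0$, the values $A_n(a)$ tend to infinity with opposite signs. Wherever $|A_n|\le3$, we have $\nu\sim\mu^{-n}$ and
$$A_n'=d\mu^{2n}\nu'+O(n|\mu|^n).$$
The first term has modulus at least a constant times $|\mu|^{n(1+1/k)}$. Hence $|A_n'|\to\infty$ there.

Apply Lemma 5 to $F_A+R_n(a,\cdot)$, treating $A$ and $a$ as independent parameters. Its splitting function $\Delta_n(A,a)$ converges to $\Delta^0(A)$ in $C^1$. The splitting function of the actual family is $a\mapsto\Delta_n(A_n(a),a)$, which therefore has a simple zero for large $n$. The saddle is nonresonant because its value of $\theta$ tends to infinity. So $\mathcal T_b\ne\emptyset$. ∎

*Proof of Theorem A.* The first assertion is Lemma 10.

Fix $k$ and an open interval $W$ with rational endpoints. Let
$$O_W=\{b:\ 0<|b|<1,\ \mathcal T_b\cap W\neq\emptyset\}.$$
Take $b_0\in O_W$ and a corresponding tangency arc $a=g(b)$. If the saddle has period $N$, then $|\lambda\mu|=|b|^N$. So Theorem B applies on an interval $J$ around $b_0$. Shrink $J$ so that $g(J)\subset W$.

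For every small $\varepsilon$, the resulting function $g_\infty$ takes values in $W$. By Theorem B(1), conclusion 1 holds for $W$ and all $b\in J$ outside a set of measure $\varepsilon$.

By Theorem B(2), there is $s_0>0$ such that for $|s|<s_0$ the function $g_\infty+s$ takes values in $W$ and
$$\big|\{b\in J:\ (g_\infty(b)+s,\,b)\in\mathcal E_k\}\big|\ge|J|-\varepsilon.$$
Integrate over $s$, using Lemma 8 and Fubini's theorem. It follows that the set of $b\in J$ for which $\{a\in W:(a,b)\in\mathcal E_k\}$ has positive measure has measure at least $|J|-\varepsilon$.

Let $\varepsilon\to0$. Both conclusions then hold, for this $W$ and $k$, for almost every $b\in J$. Countably many such intervals $J$ cover $O_W$. Discard the exceptional null sets for all rational $W$ and all $k$. By Lemma 9, every nonempty open interval in $\mathcal N_b$ contains a rational interval $W$ with $b\in O_W$. This proves conclusions 1 and 2.

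Finally, for almost every small $b>0$ these conclusions hold in a subinterval of $(1,2)$. By Fubini's theorem, $\mathcal E_k\cap\big((0,2)\times(0,1)\big)$ has positive area. The set of parameters there with infinitely many strange attractors projects onto a set containing almost every small $b>0$, so its Hausdorff dimension is at least $1$. ∎
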